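\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\numberwithin{equation}{section}
\begin{document}

\title{Higher connectivity of moduli spaces of vector bundles on K3 surfaces}
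\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the moduli space of $\mu$-stable vector bundles on a K3 surface with the space of all topological bundles of the same type. For every Mukai vector of rank at least $4$ and every polarization, we determine the exact connectivity of the comparison map in terms of the Mukai lattice. We do the same for $\mu$-stable sheaves of any positive rank. In the lowest degrees this extends Yoshioka's results on non-emptiness, irreducibility and the second cohomology group. In higher degrees it gives the optimal range in the Atiyah--Jones conjecture.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Throughout, $X$ is a complex projective K3 surface, $\omega$ is the class of a point and $H$ is an ample divisor. For a Mukai vector $v=r+\xi+a\omega$ with $\xi\in\NS(X)$, we have $\langle v^2\rangle=(\xi^2)-2ra$. We put
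\[
p(v):=\langle v^2\rangle/2+1 .
\]
For $r>0$, let $M_H(v)\supset M_H(v)^{\mu s}\supset N_H(v)$ be the moduli spaces of stable sheaves, $\mu$-stable sheaves and $\mu$-stable vector bundles. They are smooth of dimension $2p(v)$. Calligraphic letters denote the corresponding stacks.

Suppose that $v$ is primitive and $H$ is general. Yoshioka [Y1, Thm.~0.1], [Y2] proved that $M_H(v)\neq\emptyset$ exactly when $p(v)\geq0$, and that $M_H(v)$ is then deformation equivalent to $\Hilb_X^{p(v)}$. For $p(v)\geq2$, he also proved that Mukai's homomorphism $\theta_v:v^\perp\to H^2(M_H(v),\Z)$ is a Hodge isometry. Non-primitive vectors were treated, still for general $H$, by Kaledin, Lehn and Sorger [KLS] and by Perego and Rapagnetta [PR1], [PR2]. Bayer and Macr\`i [BM1], [BM2] extended the theory to complexes.

Irreducibility, simple connectedness and the bijectivity of $\theta_v$ describe one map in degrees $0$, $1$ and $2$. Let $\cK(v)$ and $\cB(v)$ be the components of $\Map(X,\Z\times BU)$ and $\Map(X,BU(r))$ given by $v$. By the K\"unneth theorem, $\cK(v)\simeq BU^{24}$. The universal sheaf defines maps
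\[
\tau_v:\cM_H(v)^{\mu s}\to\cK(v),\qquad \iota_v:\mathcal N_H(v)\to\cB(v).
\]
A map is \emph{$q$-connected} if it is bijective on $\pi_i$ for $i<q$ and surjective on $\pi_q$. It is \emph{exactly} $q$-connected if, moreover, it is not $(q+1)$-connected. We shall compute this number $q$.

A \emph{decomposition} of $v$ is an expression $v=v_1+\dots+v_t$, $t\geq2$, in which each $v_i$ has positive rank, has the same $H$-slope as $v$, and satisfies $\langle v_i^2\rangle\geq-2$. With $\inf\emptyset=\infty$, we set
\begin{equation}
\begin{split}
d_H(v)&:=\inf\{\langle v_1,v_2\rangle-1\mid v=v_1+v_2\text{ is a decomposition}\},\\
e_H(v)&:=\min\{\lfloor p(v)/2\rfloor+1,\ d_H(v)\}.
\end{split}
\end{equation}

\begin{thm}\label{main}
Let $v$ be any Mukai vector of rank $r>0$ and $H$ any ample divisor. Put $e=e_H(v)$.
\begin{enumerate}
\item[(1)] $M_H(v)^{\mu s}\neq\emptyset$ if and only if $e\geq1$. For $r\geq2$, the same holds for $N_H(v)$.
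\item[(2)] Assume that $e\geq1$.
\begin{enumerate}
\item[(2-1)] $\tau_v$ is exactly $(2e-1)$-connected.
\item[(2-2)] If $r\geq4$, or if $r=3$ and $2e-1\leq p(v)$, then $\iota_v$ is exactly $(2e-1)$-connected.
\end{enumerate}
\end{enumerate}
\end{thm}

Thus $M_H(v)^{\mu s}$ is irreducible if $e\geq1$. If $e\geq2$, it is simply connected and $\theta_v$ identifies its second cohomology group with $v^\perp$. Up to degree $2e-2$, the integral cohomology ring of $\cM_H(v)^{\mu s}$ is a polynomial ring with $24$ generators in each positive even degree.

For $r=3$, the only case missing from (2-2) is $2e-1=p(v)+1$. There we show that $\iota_v$ is $(2e-2)$-connected, but we do not find the exact value. We do not study $\iota_v$ for $r=2$.

For stable sheaves and a general polarization, which is the setting of [Y1] and [PR1], the result is as follows.

\begin{thm}\label{general}
Let $w$ be primitive of positive rank, let $v=mw$, and let $H$ be general. The map $\cM_H(v)\to\cK(v)$ is
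\begin{enumerate}
\item[(1)] exactly $(2\lfloor p(v)/2\rfloor+1)$-connected, if $m=1$ and $p(v)\geq0$;
\item[(2)] exactly $(2(m-1)\langle w^2\rangle-3)$-connected, if $m\geq2$ and $\langle w^2\rangle>0$.
\end{enumerate}
\end{thm}

Part (1) of Theorem \ref{general} is a formal consequence of theorems of Markman [Ma2] and G\"ottsche [G\"o], and we claim no novelty for it. Theorem \ref{main} (1) is in [Y1] for primitive $v$ and general $H$. It is the analogue of Crawley-Boevey's criterion for quivers [CB], and is close to the classification of totally semi-stable walls in [BM2, Thm.~5.7].

Dividing the source and the target of $\iota_v$ by $BU(1)$ does not change the homotopy fiber. It gives the inclusion of the instanton moduli space into the space of irreducible connections modulo gauge. Atiyah and Jones [AJ] conjectured that on $S^4$ the connectivity of this inclusion tends to infinity with $c_2$. This was proved for $SU(2)$ in [BHMM], with a range of about $c_2/2$, and then for ruled and rational surfaces in [HM] and [Ga]. For the limit $c_2\to\infty$ see [T], and for Betti numbers see [Li] and [CW]. Two special cases of Theorem \ref{main} are the following.

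\begin{cor}\label{cor}
\begin{enumerate}
\item[(1)] If $r\geq3$, $c_1=0$ and $c_2\geq2r$, then $\iota_v$ is exactly $(2c_2-4r+1)$-connected for every $H$.
\item[(2)] If $r\geq4$, $\gcd(r,c_1)=1$, $p(v)\geq0$ and $H$ is general, then $\iota_v$ is exactly $(2\lfloor p(v)/2\rfloor+1)$-connected. This range grows like $rc_2$.
\end{enumerate}
\end{cor}

\subsection{Outline of the proof}
In section 2 we prove the lower bounds of Theorem \ref{general}. For non-primitive $v$, we choose a $(-2)$-vector $s$ orthogonal to $v$. The Brill--Noether correspondences of [Y3] and [Ma1] link $v$ to the vectors $v+js$, whose moduli spaces have smaller dimension. A Lefschetz theorem along the fibers of a Lagrangian fibration, proved in the Appendix, then allows an induction on the dimension.

In section 3 we pass to $\mu$-stable sheaves and arbitrary $H$. Each decomposition $v=v_1+v_2$ with $v_1$ primitive gives an obstruction class, which is a Chern class of an index bundle, as in [AJ]. For a decomposition attaining $d_H(v)$ we distinguish two cases:
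\begin{enumerate}
\item[A.] $v_1\neq v_2$, where an integral class gives the upper bound;
\item[B.] $v_1=v_2$, where we use a class modulo $2$.
\end{enumerate}

In section 4 we remove the non-locally free sheaves. We first impose local freeness at finitely many points. Then we let the points move, using Vassiliev's simplicial resolution of discriminants [V].

\section{Preliminaries}

\subsection{Notation}
We write $\cK$ for $\cK(v)$ and identify different components by translation. Our stacks are quotient stacks, regarded as spaces by the Borel construction. In any fixed range of degrees we may replace them by smooth varieties which are open in vector bundles over them.

A map $A\to B$ is \emph{$q$-acyclic} if $H_i(B,A;\Z)=0$ for $i\leq q$. For $q<0$, every map is $q$-acyclic and $q$-connected. We use the exact sequence of a triple without comment. In a smooth variety, the inclusion of the complement of a closed subset of codimension $\geq d$ is $(2d-1)$-connected.

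\subsection{Some known results}
\begin{enumerate}
\item[(K1)] Let $v$ be primitive, $p(v)\geq0$ and $H$ general. Then $M_H(v)$ is deformation equivalent to $\Hilb_X^{p(v)}$ and $\theta_v$ is surjective ([Mu], [Y1], [Y2]). The integral cohomology of $M_H(v)$ is torsion free and even. It is generated by the Chern classes of the K\"unneth factors of a universal class in topological $K$-theory [Ma2, Thm.~1]. If $p(v)=1$, the twisted universal sheaf defines a derived equivalence.

\item[(K2)] Let $v=mw$ with $w$ primitive, $m\geq2$, $\langle w^2\rangle=2k>0$, and let $H$ be general. The moduli space of semi-stable sheaves is an irreducible symplectic variety. Its smooth locus is $M_H(v)$ and is simply connected. Any two such varieties with the same $(m,k)$ are related by locally trivial deformations coming from deformations of the surface, and by isomorphisms coming from derived (anti-)equivalences [PR1]. These operations respect the maps to $\cK$, up to self-equivalences of $\cK$. So the connectivity and acyclicity of $\cM_H(v)\to\cK$ depend only on $(m,k)$.

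\item[(K3)] Let $\Pic(X)\cong\Z$ and $\langle v^2\rangle>0$. Let $\sigma$ be a $v$-generic stability condition in Bridgeland's component [Br]. Then a derived equivalence identifies the $\sigma$-(semi-)stable objects of class $v$ with (semi-)stable sheaves on a K3 surface $M_\sigma(u)$ [BM1, sect.~7]. These sheaves are twisted in general. However, $u$ may be any primitive isotropic vector in a certain open cone. The orbit of $\omega$ under the isometries of the algebraic Mukai lattice is dense in the conic of isotropic lines. Taking $u$ in this orbit removes the twist.
\end{enumerate}

\subsection{Estimate on properly semi-stable sheaves}
We call $p(v)-\sum p(v_i)$ the \emph{defect} of $v=\sum v_i$. For two terms it equals $\langle v_1,v_2\rangle-1$.

\begin{lem}\label{sympl}
Let $T$ be a subvariety of the moduli space of simple sheaves, or of stable complexes, of class $v$. Assume that a general member of $T$ has a Jordan--H\"older filtration with factors of classes $v_1,\dots,v_t$, for slope, Gieseker or Bridgeland stability. Then $\codim T\geq p(v)-\sum p(v_i)$.
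\end{lem}
\begin{proof}
The filtration exists in a family over a smooth variety $T'$ dominating $T$. Up to a constant, the pull-back of Mukai's form to $T'$ is the component of $\operatorname{ch}_2$ in $H^0(\Omega^2_{T'})\otimes H^2(\cO_X)$ (cf.~[HL, Ch.~10]). Hence it is the sum of the forms of the factors, and its rank is at most $2\sum p(v_i)$. On a subspace of codimension $c$, the symplectic form has rank at least $2p(v)-2c$.
\end{proof}

By the Hodge index theorem, the real Mukai vectors of a fixed slope span a hyperbolic space containing $\omega$. Those of positive rank and non-negative square lie in one closed positive cone.

\begin{lem}\label{num}
Assume that $p(v)\geq0$ and $d:=d_H(v)\geq1$. Then every decomposition of $v$ has defect $\geq d$. If $d\geq2$, every decomposition with three terms has defect $>d$.
\end{lem}
\begin{proof}
We use induction on the number $t\geq3$ of terms. If some $\langle v_i,v_j\rangle$ with $i\neq j$ is positive, then $p(v_i+v_j)\geq p(v_i)+p(v_j)$, and we merge these two terms. Otherwise, let $v_1$ be a term with least $p$. Then $\langle v_1,v-v_1\rangle\leq0$. If $p(v_1)=0$, then $p(v-v_1)>p(v)$. If $p(v_1)\geq1$, then $v-v_1$ lies in the closed positive cone. In both cases $v_1+(v-v_1)$ is a decomposition, which contradicts $d\geq1$.

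Now let $t=3$, with defect $\delta\geq d$. For each $i$,
\[
\langle v_i,v-v_i\rangle-1=p(v)-p(v_i)-p(v-v_i)\geq d.
\]
Indeed, this is the definition of $d$ if $p(v-v_i)\geq0$, and otherwise the left side exceeds $\delta$. So $\delta=\frac12\sum_i\langle v_i,v-v_i\rangle-2\geq(3d-1)/2$.
\end{proof}

\subsection{Kernels and cokernels}
The next lemma is a form of the Cayley trick. Compare the projectivization formula in [J].

\begin{lem}\label{cayley}
Let $\phi:A\to B$ be a homomorphism of vector bundles of ranks $a$ and $b$ on a smooth variety $Y$. Assume that
\[
P^+=\{x\in A\setminus0\mid\phi x=0\},\qquad P^-=\{y\in B^\vee\setminus0\mid y\phi=0\}
\]
are cut out transversally by these equations. Then $H_i(Y,P^+)\cong H_{i-2(a-b)}(Y,P^-)$.
\end{lem}
\begin{proof}
After adding an identity map of large rank to $\phi$, we may treat $A\setminus0$ and $B^\vee\setminus0$ as equivalent to $Y$. Let $U^\pm$ be the complements of $P^\pm$ in them. The section $\phi$ embeds $Y$ in the total space of $\mathcal Hom(A,B)$ as a deformation retract. Let $\widetilde P^\pm$ and $\widetilde U^\pm$ be the analogous spaces for the tautological homomorphism on this total space. Then $\widetilde P^+$ and $\widetilde P^-$ are vector bundles over $A\setminus0$ and $B^\vee\setminus0$. By transversality, the Thom isomorphisms give
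\[
H_i(\widetilde U^+,U^+)\cong H_{i+1-2b}(Y,P^+),\qquad H_i(\widetilde U^-,U^-)\cong H_{i+1-2a}(Y,P^-).
\]
The left sides agree, because $\{(\psi,x,y)\mid y\psi x=1\}$ is an affine space bundle over both $\widetilde U^+$ and $\widetilde U^-$.
\end{proof}

\section{General polarizations}

\subsection{The primitive case}\label{prim}
We prove Theorem \ref{general} (1). Put $n=p(v)$. Since $v$ is primitive, some K\"unneth factor of the universal sheaf has rank $1$. Its determinant gives a splitting $\cM_H(v)\simeq M_H(v)\times BU(1)$. As $\theta_v$ is surjective, the image of $H^*(\cK)$ contains $H^2(\cM_H(v))$. The universal sheaf differs from the universal class in (K1) by a line bundle. Hence $H^*(\cK)\to H^*(\cM_H(v))$ is surjective.

By [G\"o], the Betti number $b_{2i}(M_H(v))$ is the coefficient of $z^it^n$ in
\[
\prod_{j\geq1}(1-z^{j-1}t^j)^{-1}(1-z^jt^j)^{-22}(1-z^{j+1}t^j)^{-1}.
\]
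Apart from the factor $(1-t)^{-1}$, the largest ratio of $t$-degree to $z$-degree is that of $zt^2$. So this coefficient increases with $n$, and it equals its limit if and only if $n\geq2i$. The limit series multiplied by $(1-z)^{-1}$ is $\prod_j(1-z^j)^{-24}$, the Poincar\'e series of $\cK$. Therefore $H^{2i}(\cK)\to H^{2i}(\cM_H(v))$ is bijective for $2i\leq n$ and has a kernel for $2i>n$. Both spaces are simply connected with torsion free even cohomology, so the assertion follows. \qed

\subsection{The non-primitive case}
Let $m\geq2$ and $\langle w^2\rangle=2k>0$. We put $d=2(m-1)k-1$ and $n=p(v)=m^2k+1$. Then
\begin{equation}\label{nd}
n\geq2d+3 .
\end{equation}
We show by induction on $n$ that $\cM_H(v)\to\cK$ is $(2d-1)$-connected. By (K2) and (K3), it is enough to prove that it is $(2d-1)$-acyclic for one moduli stack of stable complexes of type $(m,k)$.

\subsubsection{Choice of the surface}
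Take an even integer $x$ such that $a:=kx^2-1>km^2+1$. Consider the lattice with basis $w,s,u$ and
\[
\langle w^2\rangle=2k,\quad\langle s^2\rangle=-2,\quad\langle s,u\rangle=a,\quad\langle u^2\rangle=\langle w,s\rangle=\langle w,u\rangle=0 .
\]
The vector $xw+s-u$ is isotropic, and its pairings with $u$ and $s$ are coprime. So the lattice splits off a hyperbolic plane, and it is the algebraic Mukai lattice of a K3 surface $X$ of Picard number one. We put $v=mw$ and
\[
Z_{t,\epsilon}(y)=\langle y,u+ts\rangle+\sqrt{-1}\,\langle y,w-\epsilon s\rangle .
\]
Fix a small $\epsilon>0$. After changing the signs of $s$ and $u$ if necessary, $Z_{a/2,\epsilon}$ is the central charge of a stability condition $\sigma_0$ in Bridgeland's component. Decreasing $t$ slightly to an irrational value, we get a stability condition $\sigma_+$.

Let $\mathcal A$ be the category of $\sigma_0$-semi-stable objects of phase $1/2$. Their classes have the form $\lambda w+js$. For a stable one, we have $j^2\leq k\lambda^2+1$ and $k\lambda+\epsilon j>0$. So either $\lambda\geq1$ or the class is $s$. A semi-stable object $S$ of class $s$ exists [BM1, Thm.~6.8]. It is therefore stable, and it is the only stable object of $\mathcal A$ with $\lambda=0$.

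\begin{lem}\label{fib}
There are a K3 surface $Y$ with $\Pic(Y)=\Z h$, $(h^2)=2k$, and an equivalence between $\mathbf D(X)$ and a twisted derived category of $Y$, with the following properties. It takes $S$ to a vector bundle of rank $a$. It identifies the $\sigma_+$-(semi-)stable objects of class $v$ with the (semi-)stable one-dimensional sheaves of a fixed class, whose supports lie in $|mh|$.
\end{lem}
\begin{proof}
Starting at $\sigma_+$, we first decrease $\epsilon$ to $0$ and then let $t$ tend to $0$. On the first part of this path $t$ is irrational. So we meet no wall for $v$, and no $(-2)$-vector has central charge $0$. Moreover $S$ stays stable, because $|Z(s)|$ is smaller than $|Z(y)|$ for all $y\neq0,\pm s$ with $\langle y^2\rangle\geq-2$. Its phase becomes $0$.

On the second part, let $y=\lambda w+\alpha s+\beta u$ satisfy $\operatorname{Re}Z(y)=0$, $0\leq\lambda\leq m$ and $(\alpha,\beta)\neq0$. As $0<t<a/2$, we get $\alpha\beta<0$. Hence $\langle y^2\rangle\leq2km^2-2-2a<-2$. So this part also lifts to a path of stability conditions which meets no wall for $v$.

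Along the second part, a stable object of phase $0$ has class $s$, or class $\alpha s+\beta u$ with $\alpha\geq0$ and $\beta\geq1$. Hence all semi-stable objects of class $u$ are stable. They form a K3 surface $Y$, and we get an equivalence which sends their shifts by $1$ to skyscraper sheaves [BM1, sect.~7]. The other stable objects of phase $0$ become vector bundles [Br, Lem.~10.1]. We have $\NS(Y)=u^\perp/\Z u=\Z w$, and $v$ has rank $0$ on $Y$. Finally, $t\to0$ is the large volume limit on $Y$, where stability is that of sheaves (cf.~[BM2, sect.~11]).
\end{proof}

\subsubsection{Brill--Noether correspondences}
For $j\geq0$, let $\cM_j$ be the stack of $\sigma_+$-stable objects of class $v+js$. Only finitely many $j$ occur, and $\sigma_+$ is generic for all of them. An object $G$ of $\cM_j$ lies in $\mathcal A$ and satisfies $\Hom(G,S)=0$ and $\chi(S,G)=2j$.

Let $\cU_j$ be the stack of those $G\in\mathcal A$ of class $v+js$ which satisfy $\Hom(G,S)=0$ and have exactly one Jordan--H\"older factor $E$ other than $S$. Such a $G$ is an extension of $E$ by a direct sum of copies of $S$, and its proper subobjects are sums of copies of $S$. So $\cU_j$ is an open substack of $\cM_j$. For $j\geq1$, the non-split sequences $0\to S\to G\to G'\to0$ give two descriptions of one space:
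\begin{equation}\label{Pj}
\begin{split}
P_j&=\{(G,\psi)\mid G\in\cU_j,\ 0\neq\psi\in\Hom(S,G)\}\\
&=\{(G',\eta)\mid G'\in\cU_{j-1},\ 0\neq\eta\in\Ext^1(G',S)\}.
\end{split}
\end{equation}
The two resulting maps $P_j\to\cK$ differ by a translation.

\begin{lem}\label{petri}
Let $G\in\cU_j$ or $G\in\cM_0$. If $\psi\in\Hom(S,G)$ and $\eta\in\Ext^1(G,S)$ are non-zero, then $\psi\eta\neq0$ in $\Ext^1(G,G)$.
\end{lem}
\begin{pf*}
\end{pf*}
\begin{proof}
Let $\pi:\widetilde G\to G$ be the extension given by $\eta$. Then $\Hom(\widetilde G,S)=0$. If $\psi\eta=0$, then $\psi$ extends to $\widetilde G$. So it suffices to show that $\Hom(\widetilde G,G)=\C\pi$.

Let $G\in\cU_j$. After subtracting a multiple of $\pi$, a map $\widetilde G\to G$ induces $0$ on the quotient $E$. Its image is then a sum of copies of $S$, so it vanishes.

Let $G\in\cM_0$. The coefficient of $s$ is positive for non-zero proper subobjects of $G$, and negative for non-zero proper quotients. Suppose that a map $\widetilde G\to G$ has a non-zero proper image $I$. The quotient of $I$ by the image of $S$ is a proper quotient of $G$ whose coefficient of $s$ is non-negative. So this quotient is $0$ and $I=S$, which is impossible. Thus every non-zero map $\widetilde G\to G$ is surjective. Choose a simple quotient $E$ of $G$ in $\mathcal A$. Then every non-zero map induces an injection $\Hom(G,E)\to\Hom(\widetilde G,E)$, and $\pi$ induces a bijection. A linear space of complex matrices whose non-zero members are invertible has dimension at most $1$.
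\end{proof}

Put $d_j=d-j(j-1)$.

\begin{lem}\label{bad}
The locus in $\cM_j\setminus\cU_j$ where $\dim\Ext^1(S,G)=i$ has codimension at least $d_j+i$ in $\cM_j$.
\end{lem}
\begin{proof}
Let $m_\nu w-k_\nu s$, $1\leq\nu\leq t$, be the classes of the Jordan--H\"older factors other than $S$. We have $t\geq2$ and $m_\nu\geq1$. Also $k_\nu\geq0$, because the pairing with $s$ is non-negative. The multiplicity of $S$ is $j+\sum k_\nu$, and it is at least $\dim\Hom(S,G)=2j+i$. By Lemma \ref{sympl}, the codimension is at least
\[
(m^2k+1-j^2)-\sum(m_\nu^2k+1-k_\nu^2)\geq d-j^2+\sum k_\nu\geq d_j+i.\qedhere
\]
\end{proof}

\begin{lem}\label{chain}
For $j\geq1$, the map $P_j\to\cK$ is $(2d_j-1)$-acyclic.
\end{lem}
\begin{proof}
We use descending induction on $j$, and may assume that $d_j\geq1$. By \eqref{nd}, $1<p(v+js)=n-j^2<n$. If $v+js$ is primitive, then $\lfloor p(v+js)/2\rfloor+1\geq d+2-j^2/2\geq d_j$. If its divisibility is $m'\geq2$, then $m'\leq m$ and $j\geq2$, so
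\[
\frac{m'-1}{m'^2}\langle(v+js)^2\rangle-1\geq d-\frac{j^2}2\geq d_j .
\]
By (K3), section \ref{prim} and the induction on $n$, the map $\cM_j\to\cK$ is $(2d_j-1)$-connected. By Lemma \ref{bad}, so is $\cU_j\to\cK$.

Since $d_{j+1}=d_j-2j$, the assertion for $j+1$ shows that $P_{j+1}\to\cU_j$ is $(2d_j-4j-1)$-acyclic. We apply Lemma \ref{cayley} to a two-term complex on $\cU_j$ representing $\mathbf R\Hom(S,G)$, which has rank $2j$. By \eqref{Pj} we have $P^+=P_j$ and $P^-=P_{j+1}$. By Serre duality, transversality is Lemma \ref{petri}. Hence $P_j\to\cU_j$ is $(2d_j-1)$-acyclic.
\end{proof}

\subsubsection{End of the induction}
Let $P=\{(F,\eta)\mid F\in\cM_0,\ 0\neq\eta\in\Ext^1(F,S)\}$. By Lemma \ref{petri}, it is smooth of dimension $2n-1$. By Lemma \ref{bad}, $P\setminus P_1$ has codimension $\geq d$.

We now work on the surface $Y$ of Lemma \ref{fib}. Let $B\subset|mh|\cong\mathbb P^n$ be the set of integral curves. Since $\dim|jh|=j^2k+1$, its complement has codimension $d$. The fibers of the support map are Lagrangian [S, Thm.~3]. So the part $\cM_B$ of $\cM_0$ lying over $B$ has a complement of codimension $\geq d$.

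We claim that the same holds for the part $P_B$ of $P$ over $B$. It is enough to show that the fibers of $P_1\to|mh|$ have dimension $\leq n-1$. Consider the stratum of $\cU_0$ formed by the extensions $0\to S^{\oplus i}\to F\to E\to0$, $i\geq1$. On it $\dim\Ext^1(F,S)=i$ and $p(v(E))=n-i^2$. The fibers of $F\mapsto E$ are Grassmannians. On such a Grassmannian, the pull-back of $\cO_{|mh|}(1)$ is the determinant of the derived fiber of $F$ at a point of $Y$. This line bundle is non-trivial because $\rk S\neq0$. So the support map is finite on these Grassmannians. Therefore a fiber of the support map in our stratum maps quasi-finitely to the moduli space of the objects $E$. Its image is isotropic, by the additivity used in Lemma \ref{sympl}. So its preimage in $P_1$ has dimension at most $(n-i^2)+(i-1)\leq n-1$.

By Lemma \ref{chain} for $j=1$, the maps $P\to\cK$ and $P_B\to\cK$ are $(2d-1)$-acyclic. On a curve $C\in B$ the Brauer class is trivial, and $\Ext^1_Y(F,S)=\Hom_C(F,S|_C\otimes\omega_C)$. Lemma \ref{lef} in the Appendix applies with $g=n$ and $\chi=0$. By proper base change and the Leray spectral sequence, $P_B\to\cM_B$ is $(n-1)$-acyclic. By \eqref{nd}, $\cM_B\to\cK$ is $(2d-1)$-acyclic, and so is $\cM_0\to\cK$. This proves the lower bound in Theorem \ref{general} (2). \qed

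\section{Arbitrary polarizations}

In this section $n=p(v)$, $d=d_H(v)$ and $e=e_H(v)$. We choose a general $H'$ close to $H$. For the finitely many Mukai vectors that we use, $\mu$-stability for $H$ implies $H'$-stability, which implies $\mu$-semi-stability for $H$ [HL, sect.~4.C].

\subsection{Existence and the lower bound}\label{lower}
Assume that $e\geq1$. If $v=mw$ with $w$ primitive and $m\geq2$, then $w+(m-1)w$ is a decomposition, so $1\leq d\leq(m-1)\langle w^2\rangle-1$. Hence section 2 shows in all cases that $\cM_{H'}(v)\to\cK$ is $(2e-1)$-connected. By Lemmas \ref{sympl} and \ref{num}, the complement of $\cM_H(v)^{\mu s}$ has codimension $\geq d$. Thus $\tau_v$ is $(2e-1)$-connected, and in particular $M_H(v)^{\mu s}\neq\emptyset$.

The quotients of length $j$ of a bundle of rank $r$ form an irreducible scheme of dimension $j(r+1)$ [EL]. Since $p(v+j\omega)=n-rj$, the non-locally free sheaves have codimension $\geq r-1$ in $M_H(v)^{\mu s}$. So $N_H(v)\neq\emptyset$ if $r\geq2$.

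Conversely, let $E$ be $\mu$-stable of class $v$. Then $n\geq0$. For a $\mu$-semi-stable sheaf $E_1$ of the same slope and smaller rank, we have
\begin{equation}\label{hom}
\Hom(E_1,E)=\Ext^2(E_1,E)=0 .
\end{equation}
Suppose that a decomposition satisfies $\langle v_1,v_2\rangle\leq1$, with $p(v_1)\leq p(v_2)$. If $p(v_1)=0$, then $\chi(E_1,E)>0$ for $E_1\in M_{H'}(v_1)$, contrary to \eqref{hom}. Otherwise $\langle v^2\rangle\geq0$, and by the Hodge index theorem $v_1$ is a multiple of a primitive isotropic vector $u$ with $\langle u,v\rangle\leq1$. By \eqref{hom}, the Fourier--Mukai transform of $E$ to $M_{H'}(u)$ is a shift of a bundle of rank $\leq1$. Then $E$ is zero or rigid, which is absurd. This proves Theorem \ref{main} (1). \qed

\subsection{Obstruction classes}
We show that $\tau_v$ is not $2e$-connected. If $e<d$, then $v$ is primitive by \eqref{nd}. By section \ref{prim}, $\tau_v^*$ then has a kernel in degree $2e$. So we assume that $e=d$.

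Let $v=v_1+v_2$ be a decomposition of defect $d$ with $p(v_1)\leq p(v_2)$. Then $v_1$ is primitive. Indeed, if $v_1=lu$ with $l\geq2$, then $\langle v_1,v_2\rangle\geq\langle v_1^2\rangle$ gives $\langle u,v-u\rangle<\langle v_1,v_2\rangle$.

Put $M_1=M_{H'}(v_1)$ and $R=\langle v_1,v\rangle$. The universal classes on $M_1\times X$ and $\cK\times X$ define an index class $y=-\chi(\cE_1,\cE)$ in $K(M_1\times\cK)$. By \eqref{hom}, it is represented over $M_1\times\cM_H(v)^{\mu s}$ by a bundle $\mathcal Ext^1$ of rank $R$. So $c_{R+1}(y)$ lifts to a relative class. As $R+1=\dim M_1+d$, integration over $M_1$ gives
\[
\rho(v_1)\in H^{2d}(\cK,\cM_H(v)^{\mu s};\Z).
\]

Let $E$ be a simple, properly $\mu$-semi-stable sheaf of class $v$. Take a general small ball $D$ of complex dimension $d$ through $E$ in its deformation space. By Lemmas \ref{sympl} and \ref{num}, all other points of $D$ are $\mu$-stable. So we get a class $[D]\in H_{2d}(\cK,\cM_H(v)^{\mu s})$. Suppose that one of the groups $\Hom(E_1,E)$ and $\Hom(E,E_1)$ vanishes for all $E_1\in M_1$. Then $y$ is given on $M_1\times D$ by a two-term complex. By the Thom--Porteous formula, $\pm\rho(v_1)[D]$ is the degeneracy number of this complex. If the other group is non-zero at only finitely many points of $M_1$, each of them contributes a positive multiplicity.

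\subsection{Case A}
Here $v_1\neq v_2$. If some decomposition of defect $d$ has $p(v_1)=0$, then $M_1$ is a point. In that case $y$ is a projection $BU^{24}\to BU$, so $c_d(y)\neq0$ on $\cK$, and we are done. We assume that there is no such decomposition. Then $\rk v_2\geq2$. For if $\rk v_2=1$, passing to $(v_1-j\omega)+(v_2+j\omega)$ with $j=p(v_2)$ would not increase the defect.

If $d=1$, the Hodge index theorem shows that $v_1$ is isotropic, so $M_1$ is a K3 surface. Let $\beta$ be the Bott class on $S^2$, and map $S^2$ to $\cK$ by $v+\beta\otimes v_1$. On $M_1\times S^2$, the class $y$ differs from a pull-back from $M_1$ by $\pm\beta\otimes[\mathrm{pt}]$. So $\int c_3(y)=\pm2$ and $\rho(v_1)\neq0$.

Let $d\geq2$. By the second part of Lemma \ref{num}, $d_H(v_i)\geq1$ for $i=1,2$. By section \ref{lower}, there are a $\mu$-stable sheaf $F_1$ of class $v_1$ and a $\mu$-stable bundle $F_2$ of class $v_2$. We claim that
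\[
\Hom(E_1,F_2)=\Hom(F_2,E_1)=0\quad\text{for all }E_1\in M_1 .
\]
Otherwise $E_1$ has a $\mu$-stable factor $E'$ with double dual $F_2$. Then $p(v(E'))\geq p(v_2)\geq p(v_1)$. By Lemma \ref{num} for $v_1$, this forces $E_1=E'=F_2$, which contradicts $v_1\neq v_2$.

Take a non-split extension $0\to F_1\to E\to F_2\to0$. By the claim, $E$ is simple and $\Hom(E,E_1)=0$ for all $E_1\in M_1$. Also $\Hom(E_1,E)\neq0$ only for $E_1=F_1$. Hence $\rho(v_1)[D]\neq0$.

The last paragraph applies equally to Gieseker stability, with $H$ general and $F_1,F_2$ stable of classes $w$ and $(m-1)w$. This gives the upper bound in Theorem \ref{general} (2) for $m\geq3$.

\subsection{Case B}
Here $v=2w$, with $w$ primitive and $d=\langle w^2\rangle-1$. The group $H_{2d}(\cK,\cM_H(v)^{\mu s})$ surjects onto $H_{2d}(\cK,\cM_{H'}(v))$. So both Theorem \ref{main} (2-1) and Theorem \ref{general} (2) will follow if the latter group is non-zero. By (K2), we may assume that $\Pic(X)=\Z H$, $r=2$, $c_1=0$ and $c_2=2l$ with $l\geq2$. Then $d=2l-3$. For $0\leq j<l$, the choice $M_1=\Hilb_X^j$ gives a class $\rho_j$ of degree $2d$.

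A properly $\mu$-semi-stable sheaf $E$ fits in $0\to\cO_X\to E^{\vee\vee}\to I_W\to0$. The length $i$ of $W$ is $0$ or at least $2$, and $i<l$ if $E$ is stable. By [EL], the sheaves with a given $i\leq l$ form an irreducible family $T_i$. Its general member $E$ is simple and is described as follows.
\begin{itemize}
\item For $i=0$, it is the kernel of a general map $\cO_X^{\oplus2}\to\cO_Z$, where $Z$ consists of $2l$ points.
\item For $i\geq2$, it is an extension of $I_W$ by $I_Z$ which is locally free along $W$. Here $Z$ and $W$ are reduced and disjoint, and $h^0(E^{\vee\vee})=1$.
\end{itemize}
The numbers of moduli are $6l-3$ and $2i+(i-2)+3(2l-i)-1=6l-3$. So each $T_i$ has codimension $d$. Let $D_i$ be a transversal ball at $E$. We have $\Hom(I_{W'},E)=0$ for all $W'$ of length $j<l$. With a suitable sign, $\rho_j[D_i]$ therefore counts maps $\phi:E\to I_{W'}$.

For $\phi\neq0$, the cokernel of $\phi_*:\Ext^1(E,E)\to\Ext^1(E,I_{W'})$ is dual to the kernel of $\Ext^1(I_{W'},E)\to\Ext^1(E,E)$. Factoring $\phi$ through its image, we get
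\begin{equation}\label{cok}
\dim\coker\phi_*\leq\dim\Ext^1(\coker\phi,E)+\dim\Hom(\ker\phi,E)-1 .
\end{equation}

Let $i\geq2$. Then $\phi$ exists exactly when $W'\subset W$, and the right side of \eqref{cok} is $0$. So the degeneracy locus is smooth, and it is the \'etale cover of $T_i$ given by the subsets of $W$. Thus $\rho_j[D_i]=\binom ij$.

Let $i=0$. For $j\geq2$ there is no $\phi$. For $j=1$ there are $2l$ points, which have equal multiplicities because monodromy permutes them. For $j=0$, the degeneracy number is that of a $(2l-2)\times2$ matrix on $D_0$ which vanishes at $E$. The right side of \eqref{cok} is $1$ for every $\phi\neq0$, so $\ker\phi_*$ is exactly the tangent space of $T_0$. Hence the linear part of the matrix is injective away from the origin. The degeneracy number is then the degree of the Segre variety $\mathbb P^1\times\mathbb P^{2l-3}$, which is $2l-2$.

Consequently $\sum_{j<l}\rho_j$ is even on $[D_i]$ for all $i<l$, and its value on $[D_l]$ is $2^l-1$. The image of $H_{2d}(\cM_H(v),\cM_H(v)^{\mu s})$ lies in the span of the $[D_i]$ with $i<l$. So $[D_l]\neq0$ in $H_{2d}(\cK,\cM_H(v))$. \qed

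\section{Vector bundles}

In this section $r\geq3$. For an integer $q$ we put $q_j=q-(2r-3)j$.

\begin{prop}\label{transfer}
Assume that $\tau_{v+j\omega}$ is $q_j$-connected for all $j\geq0$. Then $\iota_v$ is $q$-connected. If $\iota_v$ is $(q+1)$-connected, so is $\tau_v$.
\end{prop}

\subsection{Notation}
Let $Y'\subset Y$ be a closed embedding of manifolds, and let $K$ be the cone of the natural map $\omega_{Y'}\to\omega_Y$ of dualizing complexes. For a map $T\to Y$ from a locally compact space, put $h_i(T)=H_c^{-i}(T,K|_T)$. We use three standard properties.
\begin{enumerate}
\item[(h1)] If $T$ is open in $Y$, then $h_i(T)=H_i(T,T\cap Y')$.
\item[(h2)] A closed subset of $T$ and its complement give a long exact sequence. In particular, if $Y'\to Y$ is a homotopy equivalence and $T\subset Y$ is closed, then $h_{i+1}(T)\cong h_i(Y\setminus T)$.
\item[(h3)] Suppose that $T$ maps to a space of real dimension $\leq\delta$, and that $h_i$ of each fiber vanishes for $i\leq N$. Then $h_i(T)=0$ for $i\leq N-\delta$.
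\end{enumerate}

Fix $k_0\geq q+2$ larger than the length of $E^{\vee\vee}/E$ for all $E\in M_H(v)^{\mu s}$. For a set $\Sigma\subset X$ with $1\leq|\Sigma|\leq k_0$, put $I=I_\Sigma^{k_0+1}$ and $R=\cO_X/I$. Let $\widehat\cO$ be the completion of $\cO_X$ along $\Sigma$, with radical $\m$. Choose $m$ such that all the sheaves $IE(mH)$ are globally generated and have no higher cohomology.

Put $B=\cO_X(-mH)^{\oplus b}$, trivialized near $\Sigma$. Let $Q$ be the scheme of quotients $B\to E$ with $E\in M_H(v)^{\mu s}$. It is open in a vector bundle over $\cM_H(v)^{\mu s}$, and the codimension of the complement tends to infinity with $b$. We take $b$ large and treat maps whose connectivity tends to infinity with $b$ as equivalences. On $Q\times X$ we have
\[
0\to A\xrightarrow{\ \phi\ }B\to\cE\to0,
\]
where $A$ is locally free of rank $a=b-r$.

\subsection{Local freeness at finitely many points}
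Let $\cK^\Sigma$ be the homotopy fiber of the evaluation map $\cK\to BU^\Sigma$. Maps from $T$ to it are given by classes in $K(T\times X,T\times\Sigma)$. Let $M^\Sigma(v)$ be the space of $\mu$-stable sheaves of class $v$ which are locally free along $\Sigma$, together with bases of their fibers at $\Sigma$. It maps to $\cK^\Sigma$.

Let $\widetilde Q\to Q$ be the bundle of isomorphisms $\alpha:R^a\to A\otimes R$. It is the homotopy fiber of $Q\to BU(a)^\Sigma$. So $\widetilde Q\to\cK^\Sigma$ has the same homotopy fiber as $\tau_v$. We define
\[
f:\widetilde Q\to V:=\Hom_R(R^a,R^b),\qquad f=\phi\alpha .
\]
For $\psi\in V$, let $j_x(\psi)$ be the length at $x\in\Sigma$ of the cokernel of the transpose $\psi^t$. Put $j(\psi)=\sum_xj_x(\psi)$.

\begin{lem}\label{fiber}
\begin{enumerate}
\item[(1)] $f$ is smooth.
\item[(2)] For $j\geq1$, the condition $j_x\geq j$ has codimension $\geq rj+1$ in $V$.
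\item[(3)] If $j=j(\psi)\leq k_0$, then $f^{-1}(\psi)\to\cK^\Sigma$ is equivalent to $M^\Sigma(v+j\omega)\to\cK^\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We need the surjectivity of $\Hom(A,E)\to\Hom(A,E\otimes R)$. The analogous map for $B$ is surjective. So it is enough that $\Ext^1(E,E)\to H^0(\mathcal Ext^1(E,E))$ be surjective. This holds because $E^{\vee\vee}$ is simple, so that $H^2(\mathcal Hom(E,E))\to\Ext^2(E,E)$ is bijective.

(2) The quotients of $\cO_{X,x}^a$ of length $j$ form a variety of dimension $aj-1$ [EL]. It takes $bj$ linear conditions for a given quotient to annihilate the image of $\psi^t$.

(3) Lift $\psi$ to $\widehat\psi$ over $\widehat\cO$ and put $F=\coker\widehat\psi$. By Nakayama's lemma, $\coker\widehat\psi^t$ has length $j$. So $F$ is torsion free and $F^{\vee\vee}/F$ has length $j$. The image of $\widehat\psi^t$ contains $\m^j\widehat\cO^a$. This has two consequences:
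\begin{enumerate}
\item[(a)] $\ker\psi\subset\m R^a$;
\item[(b)] every other lift $\widehat\psi+\varepsilon$ equals $(1+u)\widehat\psi$, where $u\equiv0\bmod\m$ can be chosen linear in $\varepsilon$.
\end{enumerate}

Put $\nu=k_0+1+j$. Let $M'$ be the space of sheaves $E'\in\cM_H(v+j\omega)^{\mu s}$, locally free along $\Sigma$, with an isomorphism $E'/\m^\nu E'\cong F^{\vee\vee}/\m^\nu F^{\vee\vee}$. It is an affine space bundle over $M^\Sigma(v+j\omega)$. A point of $M'$ gives a sheaf $E=\ker(E'\to F^{\vee\vee}/F)$ with an isomorphism $E\otimes R\cong F\otimes R$. A point of $f^{-1}(\psi)$ also gives a sheaf with such an isomorphism. Let $L$ be the space of pairs of such points, with an identification of the two sheaves under which the two isomorphisms agree modulo $\m$.

By (b), $L\to f^{-1}(\psi)$ is a principal bundle. Its group $U$ consists of the automorphisms of $F^{\vee\vee}/\m^\nu F^{\vee\vee}$ which preserve $F$ and act trivially on $F/\m F$. This group is unipotent.

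A point in a fiber of $L\to M'$ is obtained by three choices: an isomorphism $E\otimes R\cong F\otimes R$ with given reduction, a surjection $B\to E$ lifting $R^b\to F\otimes R$, and a map $\alpha$ with $\phi\alpha=\psi$. By (a), $\alpha$ is automatically invertible. The first and third choices form affine spaces. The second forms an affine space with a subset of large codimension removed. So both projections from $L$ are equivalences.

On $L\times X$, the classes of $E$ and $E'$ differ by the constant class of $F^{\vee\vee}/F$. The two trivializations of the derived restriction of $E$ to $\Sigma$ agree on the local sections given by (b). In general they differ by the action of $U$, so they are homotopic. Hence the two maps $L\to\cK^\Sigma$ agree up to translation.
\end{proof}

We embed $Y'=\widetilde Q$ in $Y=\widetilde Q\times V$ as the graph of $f$. For $T\subset V$, we write $h_i(T)$ for $h_i(\widetilde Q\times T)$. Since $f$ is smooth, Poincar\'e duality gives
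\[
h_{i+2\dim V}(\{\psi\})=H_i(\widetilde Q,f^{-1}(\psi)).
\]
Let $V_0\subset V$ be the open set where $j=0$. Let $V_1$ be the closed set where $j_x\geq1$ for all $x\in\Sigma$.

\begin{lem}\label{finite}
Under the assumption of Proposition \ref{transfer}, $M^\Sigma(v)\to\cK^\Sigma$ is $q$-acyclic, and $h_i(V_1)=0$ for $i\leq q+5|\Sigma|$.
\end{lem}
\begin{proof}
We use induction on $q$, the first assertion being empty for $q<0$. The assumption for $(v,q)$ implies the one for $(v+j\omega,q_j)$. Let $j=j(\psi)\geq1$. By induction and Lemma \ref{fiber} (3), $f^{-1}(\psi)\to\cK^\Sigma$ is $q_j$-acyclic. (For $j>k_0$ there is nothing to prove, as $q_j<0$.) Since $\widetilde Q\to\cK^\Sigma$ is $q$-connected, $f^{-1}(\psi)\to\widetilde Q$ is $q_j$-acyclic.

Consider a stratum on which all $j_x$ are constant and $t\geq1$ of them are positive. By Lemma \ref{fiber} (2) and (h3), its $h_i$ vanishes for
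\[
i\leq q_j+2(rj+t)=q+3j+2t .
\]
Since $j\geq t$, this proves the assertion on $V_1$. By (h2), it also gives $h_i(V_0)=0$ for $i\leq q$.

The description in Lemma \ref{fiber} (3) works in families over $V_0$. So, in our range of degrees, the groups $H_i(\widetilde Q,f^{-1}(\psi))$ form local systems on $V_0$. They are constant, because $V_0$ is simply connected. By the Leray spectral sequence, the lowest non-zero one equals $h_i(V_0)$. Hence $f^{-1}(\psi)\to\widetilde Q$ is $q$-acyclic for $\psi\in V_0$. The first assertion now follows from Lemma \ref{fiber} (3).
\end{proof}

\subsection{Proof of Proposition \ref{transfer}}
Let $\Gamma\to Q$ be the fibration whose fiber over $z$ is the space of continuous, fiberwise injective homomorphisms $A_z\to B$ on $X$. It is the homotopy pull-back of $\Map(X,Gr(a,b))\to\Map(X,BU(a))$, and so of $\cB(v)\to\cK$. Hence $\Gamma\to\cB(v)$ has the same homotopy fiber as $\tau_v$. Let $Q^\circ\subset Q$ be the locus of vector bundles. Then $\phi$ defines a map $Q^\circ\to\Gamma$, and its composite with $\Gamma\to\cB(v)$ is $\iota_v$. Both assertions follow once we show that $Q^\circ\to\Gamma$ is $q$-connected.

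The maps $Q^\circ\to Q$ and $\Gamma\to Q$ are $(2r-3)$-connected, which settles the case $q\leq2$. For larger $q$ all these spaces are simply connected. So it is enough to prove that $Q^\circ\to\Gamma$ is $q$-acyclic.

Choose finitely many continuous semi-algebraic sections generating $\mathcal Hom(A,B)$ on $Q\times X$. Multiply them by the polynomials of bounded degree on $X$, for a real algebraic embedding of $X$ in a Euclidean space. Let $W$ be the span. For large degree, $W$ takes arbitrary values at any $2k_0$ points of any $\{z\}\times X$. We now put $Y=Q\times W$ and $Y'=Q\times\{0\}$. For $y=(z,w)$, let $Z_y\subset X$ be the set where $\phi_z+w_z$ is not injective. Put $\Delta=\{y\mid Z_y\neq\emptyset\}$.

By the Stone--Weierstrass theorem and partitions of unity, the direct limit of the spaces $Y\setminus\Delta$, as the degree grows, is weakly equivalent to $\Gamma$. By (h1) and (h2), we have to show that
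\begin{equation}\label{goal}
h_i(\Delta)=0\quad\text{for }i\leq q+1 .
\end{equation}

For $|\Sigma|=k\leq k_0$, put $\Delta_\Sigma=\{y\mid\Sigma\subset Z_y\}$. By evaluation, $Y$ is an affine space bundle over $\bigoplus_{x\in\Sigma}\mathcal Hom(A_x,B_x)$. Likewise $\widetilde Q\times V$ is an affine space bundle over the pull-back of this sum to $\widetilde Q$. So, up to homotopy, the pair $(\widetilde Q\times(V\setminus V_1),f^{-1}(V\setminus V_1))$ is a principal $GL_a(R)$-bundle over $(Y\setminus\Delta_\Sigma,Y'\setminus\Delta_\Sigma)$. The group is connected, so the lowest relative homology groups of the two pairs agree. Lemma \ref{finite} gives
\begin{equation}\label{pts}
h_i(\Delta_\Sigma)=0\quad\text{for }i\leq q+5k .
\end{equation}

Let $\mathcal P$ be the compact space of probability measures on $X$ supported on at most $k_0$ points. Put
\[
\widetilde\Delta=\{(y,\mu)\in Y\times\mathcal P\mid\operatorname{Supp}\mu\subset Z_y\}.
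\]
The measures with exactly $k$ points form a stratum of $\mathcal P$ of dimension $5k-1$. The fibers of $\widetilde\Delta$ over it are the sets $\Delta_\Sigma$. By \eqref{pts} and (h3), $h_i(\widetilde\Delta)=0$ for $i\leq q+1$.

It remains to compare $\widetilde\Delta$ with $\Delta$. The projection $\pi:\widetilde\Delta\to\Delta$ is proper. Let $C$ be the cone of $\Z\to\mathbf R\pi_*\Z$. For $l\leq2k_0$, the semi-algebraic set where $|Z_y|\geq l$ has real codimension at least $(2r+2-4)l\geq4l$. The fibers of $\pi$ are as follows.
\begin{itemize}
\item If $|Z_y|\leq k_0$, the fiber is a simplex. In particular $C$ vanishes on $Y'\cap\Delta$.
\item If $k_0<|Z_y|<\infty$, the fiber has dimension $k_0-1$. This happens in codimension $>4k_0$.
\item If $Z_y$ is infinite, the fiber has dimension $<5k_0$. This happens in codimension $\geq8k_0$.
\end{itemize}
So $H_c^{-i}(\Delta,K\otimes C)=H_c^{-i}(\Delta,\omega_Y\otimes C)$ vanishes for $i\leq3k_0$. By the projection formula, $h_i(\Delta)\cong h_i(\widetilde\Delta)$ for $i<3k_0$. This proves \eqref{goal}. \qed

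\subsection{Proof of Theorem \ref{main} (2-2) and Corollary \ref{cor}}
We have $p(v+\omega)=p(v)-r$. A decomposition $v+\omega=v_1+v_2$ with $\rk v_1\leq\rk v_2$ gives the decomposition $v=v_1+(v_2-\omega)$. Hence $d_H(v+\omega)\geq d_H(v)-\lfloor r/2\rfloor$. Therefore adding $\omega$ to $v$ decreases $2e_H(v)-1$ by at most $r+1$, and decreases $\min\{p(v),2d_H(v)-1\}$ by at most $r$.

For $r\geq4$ we have $r+1\leq2r-3$. So, by (2-1), Proposition \ref{transfer} applies with $q=2e-1$. For $r=3$ it applies with $q=\min\{p(v),2d_H(v)-1\}=\min\{p(v),2e-1\}$. This proves (2-2), and also the bound $2e-2$ in the remaining case of rank $3$.

In Corollary \ref{cor} (2), $v$ has no decomposition. For (1), take a decomposition $v=v_1+v_2$ with ranks $r_1\leq r_2$. The Hodge index theorem gives $\langle v_1^2\rangle/r_1+\langle v_2^2\rangle/r_2\leq\langle v^2\rangle/r=2(c_2-r)$. Hence
\[
p(v_1)+p(v_2)\leq r_2\left(\frac{p(v_1)}{r_1}+\frac{p(v_2)}{r_2}\right)\leq r_2(c_2-r)+1+r_1r_2 .
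\]
So the defect is at least $r_1(c_2-r-r_2)\geq c_2-2r+1$. Equality holds for $v_1=v(\cO_X)$. Thus $e=c_2-2r+1$, and $2e-1\leq p(v)$. \qed

\section{Appendix}

We prove the Lefschetz theorem used in section 2. It is a variant, for singular curves, of the results of Fulton and Lazarsfeld on special divisors [FL].

Let $C$ be an integral curve of arithmetic genus $g$ on a smooth projective surface $Y$. Let $\mathcal J$ be the stack of torsion free sheaves of rank $1$ and fixed degree on $C$. For a vector bundle $W$ on $C$ of rank $\geq2$, put
\[
P(W)=\{(F,\eta)\mid F\in\mathcal J,\ 0\neq\eta\in\Hom(F,W)\}.
\]
This is a Quot scheme of $W$. Put $\chi=\chi(F,W)$.

\begin{lem}\label{lef}
With coefficients in any field, $H^i(\mathcal J,P(W))=0$ for $i<g+\chi$.
\end{lem}
\begin{proof}
Fix a smooth point $x\in C$. For $l\gg0$, $P(W(lx))$ is the complement of the zero section in a vector bundle of large rank over $\mathcal J$. So it suffices to take a bundle $W'\supset W$ with $W'/W\cong\cO_x$, and to show that $U=P(W')\setminus P(W)$ satisfies $H_c^i(U)=0$ for $i<g+\chi$.

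Choose an exact sequence of bundles $0\to K\to W'\to L\to0$, where $L$ is a line bundle with $\Hom(L,W')=0$ and $W$ is the preimage of $L(-x)$. For $(F,\eta)\in U$, the composite $F\to L$ identifies $F$ with $I_Z\otimes L$. Here $Z\subset C\setminus\{x\}$ has length $t=\chi(F,L)+g-1$. The lifts $\eta$ of this inclusion correspond to the elements of $\Ext^1(L|_Z,K)$ which map to $[W']\in\Ext^1(L,K)$.

Put $G=K^\vee\otimes L\otimes\omega_C$. Let $T$ be the vector bundle over $\Hilb^t_{C\setminus\{x\}}$ with fiber $H^0(G|_Z)^\vee$, and consider
\[
\gamma:T\to S^t(C\setminus\{x\})\times H^0(G)^\vee .
\]
By Serre duality, $U$ is the preimage of $S^t(C\setminus\{x\})\times\{[W']\}$. We claim that $\mathbf R\gamma_!$ of the constant sheaf lies in perverse degrees $\geq t\rk W$. Restriction to the zero set of $k$ functions lowers such a bound by at most $k$. Since $S^t(C\setminus\{x\})$ is affine, Artin's theorem [BBD, sect.~4.1] then gives $H_c^i(U)=0$ for
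\[
i<t\rk W-h^0(G)=t+\chi(F,K)=g+\chi .
\]

The claim is local on $S^t(C\setminus\{x\})$. So we may work in an affine open set $Y_0\subset Y\setminus\{x\}$ in which $C$ has an equation $f_0$ and $G$ is trivial. Take a finite-dimensional space $V$ of functions on $Y_0$ which contains $f_0$ and surjects onto $\cO_Z$ for all $Z$ of length $t$. We enlarge it so that $H^0(G)$ lifts to $V':=V^{\oplus\rk G}$. The triples $(Z,f,\xi)$ with $f\in V$, $f|_Z=0$ and $\xi\in H^0(\cO_Z^{\oplus\rk G})^\vee$ form a vector bundle $\widetilde T$ over $\Hilb^t_{Y_0}$. Its total space has dimension $\dim V+t\rk W$. The map
\[
\widetilde T\to S^tY_0\times V\times V'^\vee
\]
is proper. It is semi-small, because the Hilbert--Chow morphism is. So the direct image of the constant sheaf lies in perverse degree $\dim\widetilde T$. We restrict to $f=f_0$, which lowers the bound by $\dim V$. Then we apply the direct image with compact supports along the affine map $V'^\vee\to H^0(G)^\vee$, which preserves the bound. This proves the claim.
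\end{proof}

\begin{thebibliography}{BHMM}
\bibitem[AJ]{AJ} M. F. Atiyah, J. D. S. Jones, Topological aspects of Yang--Mills theory, Comm. Math. Phys. 61 (1978).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).
\bibitem[BHMM]{BHMM} C. P. Boyer, J. C. Hurtubise, B. M. Mann, R. J. Milgram, The topology of instanton moduli spaces I: The Atiyah--Jones conjecture, Ann. of Math. 137 (1993).
\bibitem[BM1]{BM1} A. Bayer, E. Macr\`i, Projectivity and birational geometry of Bridgeland moduli spaces, J. Amer. Math. Soc. 27 (2014).
\bibitem[BM2]{BM2} A. Bayer, E. Macr\`i, MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations, Invent. Math. 198 (2014).
\bibitem[Br]{Br} T. Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141 (2008).
\bibitem[CB]{CB} W. Crawley-Boevey, Geometry of the moment map for representations of quivers, Compositio Math. 126 (2001).
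\bibitem[CW]{CW} I. Coskun, M. Woolf, The stable cohomology of moduli spaces of sheaves on surfaces, J. Differential Geom. 121 (2022).
\bibitem[EL]{EL} G. Ellingsrud, M. Lehn, Irreducibility of the punctual quotient scheme of a surface, Ark. Mat. 37 (1999).
\bibitem[FL]{FL} W. Fulton, R. Lazarsfeld, On the connectedness of degeneracy loci and special divisors, Acta Math. 146 (1981).
\bibitem[Ga]{Ga} E. Gasparim, The Atiyah--Jones conjecture for rational surfaces, Adv. Math. 218 (2008).
\bibitem[G\"o]{Go} L. G\"ottsche, The Betti numbers of the Hilbert scheme of points on a smooth projective surface, Math. Ann. 286 (1990).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[HM]{HM} J. C. Hurtubise, R. J. Milgram, The Atiyah--Jones conjecture for ruled surfaces, J. reine angew. Math. 466 (1995).
\bibitem[J]{J} Q. Jiang, On the Chow theory of projectivizations, J. Inst. Math. Jussieu 22 (2023).
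\bibitem[KLS]{KLS} D. Kaledin, M. Lehn, C. Sorger, Singular symplectic moduli spaces, Invent. Math. 164 (2006).
\bibitem[Li]{Li} J. Li, The first two Betti numbers of the moduli spaces of vector bundles on surfaces, Comm. Anal. Geom. 5 (1997).
\bibitem[Ma1]{Ma1} E. Markman, Brill--Noether duality for moduli spaces of sheaves on K3 surfaces, J. Algebraic Geom. 10 (2001).
\bibitem[Ma2]{Ma2} E. Markman, Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces, Adv. Math. 208 (2007).
\bibitem[Mu]{Mu} S. Mukai, On the moduli space of bundles on K3 surfaces I, in Vector bundles on algebraic varieties, Oxford Univ. Press, 1987.
\bibitem[PR1]{PR1} A. Perego, A. Rapagnetta, Irreducible symplectic varieties from moduli spaces of sheaves on K3 and Abelian surfaces, Algebr. Geom. 10 (2023).
\bibitem[PR2]{PR2} A. Perego, A. Rapagnetta, The second integral cohomology of moduli spaces of sheaves on K3 and Abelian surfaces, arXiv:2012.10649.
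\bibitem[S]{S} M. Schwald, Fujiki relations and fibrations of irreducible symplectic varieties, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem[T]{T} C. H. Taubes, The stable topology of self-dual moduli spaces, J. Differential Geom. 29 (1989).
\bibitem[V]{V} V. A. Vassiliev, Complements of discriminants of smooth maps: topology and applications, Amer. Math. Soc., 1992.
\bibitem[Y1]{Y1} K. Yoshioka, Irreducibility of moduli spaces of vector bundles on K3 surfaces, arXiv:math/9907001.
\bibitem[Y2]{Y2} K. Yoshioka, Moduli spaces of stable sheaves on abelian surfaces, Math. Ann. 321 (2001).
\bibitem[Y3]{Y3} K. Yoshioka, Some examples of Mukai's reflections on K3 surfaces, J. reine angew. Math. 515 (1999).
\end{thebibliography}

\end{document}
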